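# NON-SCHOTTKY FREE GROUPS IN THE COMPLEX HYPERBOLIC PLANE

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Maskit, every convex cocompact free group of Möbius transformations of $\hat{\mathbb C}$ is a Schottky group. We show that the corresponding statement for the complex hyperbolic plane is false. There are convex cocompact free subgroups of $PU(2,1)$ whose manifolds at infinity are aspherical and whose limit sets are wild Cantor sets.

Infinitely many such manifolds occur in a single rank. Hence the space of convex cocompact representations of a free group of large rank has infinitely many components, even up to change of generators. We also find the threshold for this behavior: convex cocompact free groups of critical exponent less than one are Schottky, and there are non-Schottky ones of exponent arbitrarily close to one.

## 1 Introduction

We study free groups acting on the complex hyperbolic plane $\mathbf H$ and on its boundary sphere $S^3$. All discrete groups in this paper are torsion-free subgroups of $PU(2,1)$, unless stated otherwise.

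### 1.1 Schottky groups

Let $G$ be discrete, with limit set $\Lambda(G)$ and ordinary set $\Omega(G)=S^3-\Lambda(G)$.

**Definition 1.1.**

- $G$ is **convex cocompact** if $(\mathbf H\cup\Omega(G))/G$ is compact.
- $M(G)=\Omega(G)/G$ is the **manifold at infinity** of $G$.
- $G$ is a **Schottky group** if there are pairwise disjoint smooth closed balls $D_1,D_1',\dots,D_n,D_n'$ in $S^3$ and generators $g_1,\dots,g_n$ such that $g_i(S^3-D_i)=\operatorname{int}D_i'$.
- A Cantor set in $S^3$ is **wild** if no homeomorphism of $S^3$ carries it into a round circle.

No condition is placed on the shape of the balls. A Schottky group is free, and its manifold at infinity is a connected sum of copies of $S^1\times S^2$.

Maskit [17] proved that a finitely generated, free, purely loxodromic subgroup of $PSL(2,\mathbb C)$ with non-empty ordinary set is a Schottky group. The Schottky groups of a given rank form a connected space [5]. The problem we settle is whether this picture persists for $PU(2,1)$:

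*Is every convex cocompact free group a Schottky group, or at least deformable to one through convex cocompact groups?*

Background on the real and complex hyperbolic settings can be found in Kapovich's surveys [15, 16].

### 1.2 Earlier work

Wild Cantor limit sets in $S^3$ were constructed by Freedman and Skora [6] for quasiconformal groups, and by Bestvina and Cooper [2] and Matsumoto [19] for Möbius groups.

In $PU(2,1)$, the closest results known to us are those of Schwartz [22] and of Parker and Will [21]. They obtain the Whitehead link complement at infinity of a virtually free group, but their groups contain parabolic elements. Schwartz [23] also obtained a closed hyperbolic manifold at infinity, using a group that is not virtually free.

Several ingredients of our construction have precedents. Fuchsian groups confined to thin tubes were used to build conformally flat manifolds by Gromov, Lawson and Thurston [11] and by Kapovich [14]. Goldman, Kapovich and Leeb [10] amalgamated Fuchsian subgroups of $PU(2,1)$. Combining groups after using separability to obtain a wide collar is an idea found in Gitik [8] and in Baker and Cooper [1]. Attaching along a curve that cancels a generator algebraically but not geometrically is the device behind Mazur's contractible manifolds [20].

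We answer both parts of the question in the negative (Theorem 7.1 and Corollaries 7.2 and 7.3), and we determine the infimum of the critical exponents of the counterexamples (Theorems 8.1 and 8.2).

## 2 Method

We start with a convex cocompact free group $A$, one of whose free generators $a$ preserves an arc $I$ of an $\mathbb R$-circle. If $I$ lies in $\Omega(A)$ and is disjoint from its other translates, it projects to a knot $K$ in $M(A)$.

We amalgamate $A$ along $\langle a\rangle$ with the Fuchsian group of a surface $F$ that has one boundary curve and a wide collar. The new group is free, because $a$ is a free generator of $A$. Its manifold at infinity is the union of $F\times S^1$ and the exterior of $K$.

The main point is to make $K$ knotted although $I$ is straight. We use a second generator to carry a short piece of $I$ onto almost all of another $\mathbb R$-circle, chosen to link its own image under $a$. A third generator, which rotates through $2\pi/N$, inserts exceptional fibers of multiplicity $N$. The collar width that we need does not depend on $N$, so the rank stays fixed.

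## 3 Preliminaries

**3.1 The Heisenberg group.** We refer to [9] for the facts in this subsection. The sectional curvature of $\mathbf H$ is normalized to lie in $[-4,-1]$. Write $\overline{\mathbf H}=\mathbf H\cup S^3$ and $S^3=\mathcal N\cup\{\infty\}$, where $\mathcal N=\mathbb C\times\mathbb R$ has the product

$$(z,t)(z',t')=(z+z',\,t+t'+2\operatorname{Im}z\overline{z'}).$$

Left translations belong to $PU(2,1)$, as do the automorphisms

$$m_\lambda(z,t)=(\lambda z,|\lambda|^2t),\qquad \lambda\in\mathbb C^*.$$

Let $\tau$ be left translation by $(1,0)$. Every translation by $(z,t)$ with $z\ne0$ is conjugate to $\tau$ by a map fixing $\infty$. A *ray* is an orbit in $\mathcal N-\{0\}$ of the group $\{m_\lambda:\lambda>0\}$.

An *$\mathbb R$-circle* is an image under $PU(2,1)$ of $S_{\mathbb R}=(\mathbb R\times\{0\})\cup\{\infty\}$. It bounds a totally geodesic plane of curvature $-1$, whose group of orientation preserving isometries lies in $PU(2,1)$. If an $\mathbb R$-circle avoids $\infty$, its projection to $\mathbb C$ is an immersion onto a lemniscate, with one transverse double point.

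A *standard pair* $(D,S)$ is an image under $PU(2,1)$ of the pair $(\{|z|^4+t^2\le1\},S_{\mathbb R})$. The arc $D\cap S$ is unknotted in $D$. Let $D^c$ denote the closure of $S^3-D$. The Korányi inversion shows that $(D^c,S)$ is again standard. Every point of an $\mathbb R$-circle $S$ has arbitrarily small neighborhoods $D$ with $(D,S)$ standard.

**3.2 Convex cocompact groups.** See [4] for equivalent definitions. A set $T$ is *precisely invariant* under a subgroup $C$ of $G$ if $C$ preserves $T$ and $gT\cap T=\emptyset$ for all $g\in G-C$.

We use the Klein combination theorem in the following form (see [18, Chapter VII], and [25] for general convergence groups). Let $G$ and $G'$ be convex cocompact.

- **(K1)** Let $D\subset\Omega(G)$ be a smooth closed ball with $D^c\subset\Omega(G')$. If $D$ and $D^c$ project injectively to $M(G)$ and $M(G')$ respectively, then $\langle G,G'\rangle=G*G'$ is convex cocompact.
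- **(K2)** Let $D_1,D_2\subset\Omega(G)$ be disjoint smooth closed balls whose union projects injectively to $M(G)$. If $b(D_1^c)=D_2$, then $\langle G,b\rangle=G*\langle b\rangle$ is convex cocompact.

In either case, the new ordinary set contains the part of each old ordinary set that lies outside the translates of the open balls. The new manifold at infinity is obtained by deleting the balls and identifying their boundary spheres.

Convex cocompact representations form an open set, on which the homeomorphism type of the manifold at infinity is locally constant [12].

Given $o\in\mathbf H$, put $|g|=d(o,go)$. The *critical exponent* $\delta(G)$ is the abscissa of convergence of $P_G(s)=\sum_{g\in G}e^{-s|g|}$. For convex cocompact $G$ it equals the Hausdorff dimension of $\Lambda(G)$ in a visual metric [3], and this is at least the Euclidean Hausdorff dimension.

**3.3 Three-manifolds.** We use the following standard facts about compact orientable three-manifolds [13].

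- **(T1)** An irreducible manifold with a compressible boundary torus is a solid torus.
- **(T2)** Suppose irreducible manifolds are glued along $\pi_1$-injective annuli or tori in their boundaries. Then the result is irreducible, and the fundamental group of each piece injects.
- **(T3)** An irreducible manifold with infinite fundamental group is aspherical.
- **(T4)** In a closed Haken manifold, a Seifert submanifold bounded by incompressible tori can be isotoped into the characteristic submanifold.

## 4 Spaces of free groups

**Definition 4.1.** $\mathcal{CC}_n$ is the space of faithful representations of the free group $F_n$ in $PU(2,1)$ with discrete, convex cocompact image.

The group $\operatorname{Aut}(F_n)$ acts on $\mathcal{CC}_n$ by change of generators.

**4.1 Summary of main results.** Sections 7 and 8 establish the following.

**Theorem 4.2.** *There is an integer $n_0$ for which the following hold.*

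1. *Infinitely many pairwise non-homeomorphic closed aspherical three-manifolds occur as $M(\Gamma)$, with $\Gamma$ convex cocompact and free of rank $n_0$.*
2. *The limit sets of these groups are wild Cantor sets, and none of their finite index subgroups is a Schottky group.*
3. *For $n\ge n_0$, the components of $\mathcal{CC}_n$ fall into infinitely many $\operatorname{Aut}(F_n)$-orbits.*

*Moreover, the infimum of $\delta(\Gamma)$ over all convex cocompact free groups that are not Schottky groups is exactly $1$.*

We do not determine the least possible $n_0$.

## 5 Knotted arcs

### 5.1 A chain of linked circles

**Lemma 5.1.** *There is an $\mathbb R$-circle $S'\subset\mathcal N$ such that the circles $\tau^kS'$, $k\in\mathbb Z$, are pairwise disjoint and $\operatorname{lk}(S',\tau S')=\pm1$.*

**Proof.** Take any $\mathbb R$-circle $S_0\subset\mathcal N$. Let $c>0$ be the difference in height between its two points above the double point of the lemniscate. The vertical translate $(0,s)S_0$ meets $S_0$ only for $s=0$ and $s=\pm c$. For $0<s<c$, its linking number with $S_0$ is the writhe of the projection, which is $\pm1$.

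Fix $s=2c/3$. Then $(0,ks)S_0$ misses $S_0$ for every $k\neq0$.

Now let $\sigma$ be translation by $(\eta,s)$, with $\eta>0$ small. If $|z|\le R$ on $S_0$, then $\sigma^k$ changes the height of each point of $S_0$ by at least $|k|(s-2\eta R)$. So $\sigma^kS_0$ misses $S_0$ for all $|k|$ beyond a bound independent of small $\eta$. For the remaining $k\ne0$, disjointness and the linking numbers persist when $\eta$ is small enough. Finally, conjugate $\sigma$ to $\tau$. □

Fix $S'$. Since $\langle\tau\rangle$ acts properly on $\mathcal N$, we may also fix a compact neighborhood $W\subset\mathcal N$ of $S'$ whose translates $\tau^kW$ are pairwise disjoint.

For an integer $N\ge1$ and $\varepsilon>0$, put

$$\lambda=\exp\frac{\varepsilon+2\pi i}{N},\qquad Y_N=(\mathcal N-\{0\})/\langle m_\lambda\rangle .$$

On the sphere $|z|^4+t^2=1$, choose a small closed disc about $(1,0)$. We require that it miss $(-1,0)$, and that it miss its images under the non-trivial rotations through multiples of $2\pi/N$. Let $\widetilde V_N$ be the union of the rays through this disc. It projects to a solid torus

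$$V_N=\widetilde V_N/\langle m_\lambda^N\rangle\subset Y_N .$$

The rays project to the fibers of a Seifert fibration of $Y_N$. For $N=1$ this is the product fibration of $S^1\times S^2$. For $N\ge2$, the manifold

$$Q_N=Y_N-\operatorname{int}V_N$$

fibers over a disc with two exceptional fibers of multiplicity $N$, which come from the two vertical rays. In particular, $Q_N$ is irreducible with incompressible boundary.

We now magnify a neighborhood of $(1,0)$. Put

$$\zeta=\tau\circ m_\varepsilon,\qquad d_N=\zeta^{-1}m_\lambda\zeta .$$

**Lemma 5.2.** *For each $N$, the following hold when $\varepsilon$ is sufficiently small:*

1. *$\zeta(W)\subset\operatorname{int}\widetilde V_N$;*
2. *the sets $d_N^jW$, $j\in\mathbb Z$, are pairwise disjoint;*
3. *$\operatorname{lk}(S',d_N^NS')=\pm1$.*

**Proof.** As $\varepsilon\to0$, the set $\zeta(W)$ shrinks to $(1,0)$. This gives (1).

For $\mu\in\mathbb C^*$ and $x\in\mathcal N$, a direct computation gives

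$$\zeta^{-1}m_\mu\zeta(x)=\Big(\frac{\mu-1}{\varepsilon},\frac{2\operatorname{Im}\mu}{\varepsilon^2}\Big)\,m_\mu(x).\tag{5.1}$$

Taking $\mu=e^{k\varepsilon}$, we see that $d_N^{kN}\to\tau^k$ for each fixed $k$. This gives (3).

Suppose that (2) fails along a sequence $\varepsilon\to0$, so that $d_N^jW$ meets $W$ for some $j=j(\varepsilon)\neq0$. Since $\zeta(W)$ shrinks to $(1,0)$, we have $\lambda^j\to1$. The argument of $\lambda^j$ is $2\pi j/N$, so eventually $j=kN$ for some $k\ne 0$.

By (5.1), $(e^{k\varepsilon}-1)/\varepsilon$ is bounded, and so $k$ is bounded. Along a subsequence $k$ is constant. Then $\tau^kW$ meets $W$, a contradiction. □

For each $N$ fix such an $\varepsilon$, and use $\zeta$ to identify $M(\langle d_N\rangle)$ with $Y_N$. Then $W$ embeds in $V_N$. Let $J_N\subset V_N$ be the image of $S'$, and let $Z_N$ be $V_N$ with an open tubular neighborhood of $J_N$ removed. Note that $W$ is the same for all $N$.

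**Lemma 5.3.** *$Z_N$ is irreducible and has incompressible boundary.*

**Proof.** Suppose $J_N$ lay in a ball in $V_N$. Then distinct lifts of $J_N$ to $\widetilde V_N$ would lie in disjoint balls, contrary to Lemma 5.2(3).

Every sphere in $Z_N$ bounds a ball in $V_N$. That ball cannot contain $J_N$, so it lies in $Z_N$. Thus $Z_N$ is irreducible. It has two boundary tori, so both are incompressible by (T1). □

### 5.2 The groups $A_N$

Put $a=d_1$ and $C=\langle a\rangle$. In this subsection $\zeta$ denotes the map chosen for $N=1$. Let $I$ be the preimage under $\zeta$ of the ray through $(-1,0)$. It is an arc of the $\mathbb R$-circle $S=\zeta^{-1}(S_{\mathbb R})$ and joins the fixed points of $a$. Its image $L$ in $Y_1=S^1\times S^2$ is a fiber disjoint from $V_1$.

Choose standard pairs $(D_1,S)$ and $(D_3,S)$ about two points of $I$ in different $C$-orbits. Choose a standard pair $(D_2,S')$ with $D_2\subset\operatorname{int}W$. Take $D_1$ and $D_3$ so small that they meet $S$ only in $I$ and project to disjoint embedded balls in $Y_1-V_1$.

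By Section 3.1 there are $b,h\in PU(2,1)$ with

$$b(D_1^c,S)=(D_2,S'),\qquad h(D_2^c,S')=(D_3,S).$$

Define

$$A_1=\langle a,b\rangle,\qquad A_N=\langle a,\,b,\,hd_Nh^{-1}\rangle\quad(N\ge2).$$

By (K2), (K1) and Lemma 5.2, each $A_N$ is convex cocompact and is free on the generators shown.

For $N\ge2$, the manifold $M(A_N)$ is assembled from

$$Y_1-\operatorname{int}(D_1\cup D_2\cup D_3)\qquad\text{and}\qquad Y_N-\operatorname{int}D_2 .\tag{5.2}$$

The map $b$ identifies $\partial D_1$ with $\partial D_2$ in the first piece. The map $h$ identifies $\partial D_2$ in the second piece with $\partial D_3$. For $N=1$, omit $D_3$ and the second piece, both here and in the next proof.

**Proposition 5.4.** *There is a $C$-invariant neighborhood $T$ of $I$ in $S^3$ such that the following hold for every $N\geq 1$.*

1. *$T$ lies in $\Omega(A_N)$ and is precisely invariant under $C$ in $A_N$.*
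2. *The exterior $X_N$ of the knot $K=I/C$ in $M(A_N)$ is irreducible and has incompressible boundary.*
3. *If $N\ge2$, then $X_N$ contains $Q_N$ as a $\pi_1$-injective submanifold.*

**Proof.** We have

$$b(I\cap D_1)=h^{-1}(I\cap D_3)=S'-\operatorname{int}D_2 .$$

We may therefore choose $T$ so thin that $T/C$ misses $V_1$ and that

$$b(T\cap D_1)\subset W-\operatorname{int}D_2,\qquad h^{-1}(T\cap D_3)\subset W-\operatorname{int}D_2 .$$

These conditions do not involve $N$.

Divide $T/C$ into three parts: the part outside $D_1\cup D_3$, the part in $D_1$, and the part in $D_3$. By Section 3.2, all three come from $\Omega(A_N)$. In the description (5.2) they are mapped as follows.

- The first part embeds in $Y_1-V_1$.
- The second embeds, by means of $b$, in the copy of $W-\operatorname{int}D_2$ in $V_1$.
- The third embeds, by means of $h^{-1}$, in the copy of $W-\operatorname{int}D_2$ in $V_N$.

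The images meet only on the gluing spheres, where the identifications are those already present in $T/C$. Hence $T/C$ embeds in $M(A_N)$, which proves (1).

The same description shows that $K$ consists of the portions of $L$, $J_1$ and $J_N$ outside the deleted balls. It meets each gluing sphere twice, so each gluing sphere meets $X_N$ in an annulus.

Cut $X_N$ along these annuli. Each deleted ball meets its curve in an unknotted arc. The resulting pieces are therefore the exterior of $L\cup J_1$ in $Y_1$ and the exterior of $J_N$ in $Y_N$. The annuli become meridional annuli in their boundary tori.

The exterior of $L$ in $Y_1$ is $V_1$ with a collar added, so the first piece is homeomorphic to $Z_1$. The second piece is $Z_N\cup Q_N$. By Lemma 5.3 and (T2), both pieces are irreducible with incompressible boundary. In particular, the meridional annuli are $\pi_1$-injective.

By (T2), $X_N$ is irreducible and the fundamental groups of its pieces inject. This proves (3), and it shows that $\pi_1(X_N)$ contains $\mathbb Z^2$. So $X_N$ is not a solid torus, and (T1) completes the proof of (2). □

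## 6 Attaching a Fuchsian group

### 6.1 Tubes and collars

Let $P$ be the plane bounded by $S$, and let $p:\overline{\mathbf H}\to P\cup S$ be the nearest point projection. It is continuous, is $1$-Lipschitz on $\mathbf H$, and commutes with the stabilizer of $P$. It makes $\overline{\mathbf H}-S$ a closed disc bundle over $P$, with boundary circle bundle $S^3-S$.

Let $f$ be the signed distance in $P$ from the axis of $a$, positive on the side of $I$. Set $f=+\infty$ on $I$ and $f=-\infty$ on the opposite open arc of $S$. On $\overline{\mathbf H}-\operatorname{Fix}(a)$ define

$$\Phi=f\circ p,\qquad E_r=\{\Phi\ge r\},\qquad T_r=E_r\cap S^3 .$$

The set $T_r$ is invariant under the one-parameter group of dilations containing $a$, and its cross-section is a disc. Thus the sets $T_r/C$ are tubular neighborhoods of $I/C$. They shrink to $I/C$ as $r\to\infty$.

**Lemma 6.1.** *There is $R_0>0$ such that, for all $N$ and all $R\ge R_0$, the set $E_R$ lies in $\mathbf H\cup\Omega(A_N)$ and is precisely invariant under $C$ in $A_N$.*

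**Proof.** Choose $r\ge0$ with $T_r\subset T$. Put $R_0=r+\kappa_0$, with $\kappa_0$ as in Lemma 8.3. By Proposition 5.4(1), only points of $\mathbf H$ need attention.

Suppose that $y\in\mathbf H\cap E_R\cap gE_R$ with $g\in A_N-C$. By Lemma 8.3, both $S^3-T_r$ and $S^3-gT_r$ have angular diameter less than $1$ as seen from $y$. These two sets cover $S^3$, because $T_r\cap gT_r=\emptyset$. This is impossible, since $S^3$ is connected and has angular diameter $\pi$. □

**Lemma 6.2.** *For all $\ell,w>0$ there is a compact orientable hyperbolic surface whose boundary is a single geodesic of length $\ell$ with an embedded collar of width $w$.*

**Proof.** Take a closed orientable hyperbolic surface with a simple closed geodesic of length $\ell$. In the associated annular cover, consider the closed $w$-neighborhood of the core geodesic. By Scott's theorem [24], this neighborhood embeds in an intermediate finite cover.

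Cut that finite cover along the core geodesic. If the result is disconnected, take either component. Otherwise, close one of the two boundary curves with a one-holed torus. □

### 6.2 The combination

Let $\ell$ be the translation length of $a$, and fix $R\ge R_0$. Let $F$ be a surface given by Lemma 6.2 with $w=R+3$, and let $k$ be its genus.

Realize $\pi_1(F)$ as a Fuchsian group $B<PU(2,1)$ preserving $P$, with boundary subgroup $C$ and with convex hull on the side of $I$. Then $B$ is convex cocompact and free of rank $2k$. By the choice of collar, the set $\{\Phi\le R+2\}$ lies in $\mathbf H\cup\Omega(B)$ and is precisely invariant under $C$ in $B$.

**Proposition 6.3.** *For every $N\geq 1$, the group $\Gamma_N=\langle A_N,B\rangle$ is convex cocompact and equals $A_N*_CB$. Its manifold at infinity is*

$$M(\Gamma_N)=X_N\cup(F\times S^1),$$

*the two pieces being glued along their boundary tori.*

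**Proof.** Consider the compact four-manifolds

$$O_A=(\mathbf H\cup\Omega(A_N))/A_N,\qquad O_B=(\mathbf H\cup\Omega(B))/B .$$

By Lemma 6.1, $\{\Phi\ge R\}/C$ embeds in $O_A$. Likewise $\{\Phi\le R+2\}/C$ embeds in $O_B$.

Delete $\{\Phi>R+1\}/C$ from $O_A$ and $\{\Phi<R+1\}/C$ from $O_B$. Glue what remains along $\{\Phi=R+1\}/C$. The result is a compact manifold $O$. Near the gluing locus it coincides with $\{R<\Phi<R+2\}/C$. Hence $O$ is locally modeled on $\overline{\mathbf H}$, with transition maps in $PU(2,1)$.

The function $\Phi$ is $1$-Lipschitz on $\mathbf H$. So every closed ball of radius $1/2$ in the interior of $O$ is a copy of such a ball in the interior of $O_A$ or of $O_B$. The interior of $O$ is therefore complete.

In the interior, each deleted set is a product of the gluing hypersurface with a half-line. That hypersurface is a plane bundle over a circle and has fundamental group $C$. By van Kampen's theorem, $\pi_1(O)=A_N*_CB$. By completeness, the holonomy is an isomorphism onto the discrete group $\Gamma_N$.

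The developing map $\widetilde O\to\overline{\mathbf H}$ is a local homeomorphism, and it is bijective on interiors. It is therefore injective, since two boundary points with the same image would have disjoint neighborhoods whose images overlap in $\mathbf H$.

Its image is $\mathbf H\cup\Omega'$, where $\Omega'$ is open in $S^3$. The group $\Gamma_N$ acts properly discontinuously on this image, so $\Omega'\subset\Omega(\Gamma_N)$. Thus $O$ is a compact dense subset of the Hausdorff space $(\mathbf H\cup\Omega(\Gamma_N))/\Gamma_N$, and so it is the whole space. It follows that $\Gamma_N$ is convex cocompact and that $M(\Gamma_N)=\partial O$.

The part of $\partial O$ that comes from $O_A$ is $X_N$. The part that comes from $O_B$ is an orientable circle bundle over $F$ minus a collar, and is therefore homeomorphic to $F\times S^1$. □

## 7 Non-Schottky groups

We keep the same group $B$ for all $N$.

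**Theorem 7.1.** *The groups $\Gamma_N$ are convex cocompact and free. The rank is $2k+1$ for $N=1$ and $n_0=2k+2$ for $N\ge2$. Each $M(\Gamma_N)$ is irreducible and aspherical, and these manifolds represent infinitely many homeomorphism types.*

**Proof.** Since $a$ is a free generator of $A_N$, we can write $A_N=C*A'$, with $A'$ free of rank one or two. Then $\Gamma_N=A_N*_CB=A'*B$ is free of the stated rank.

Both $X_N$ and $F\times S^1$ are irreducible with incompressible boundary. By (T2) and (T3), $M(\Gamma_N)$ is irreducible, Haken and aspherical. For $N\ge2$, it contains $Q_N$ as a $\pi_1$-injective submanifold.

Let $N\ge3$. By (T4), $Q_N$ can be isotoped into a Seifert component of the characteristic submanifold. There the incompressible torus $\partial Q_N$ can be made vertical or horizontal. It cannot be horizontal, since $Q_N$ is not an interval bundle. So $Q_N$ is isotopic to a union of fibers.

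The Seifert fibration of $Q_N$ is unique for $N\ge3$. Hence the characteristic submanifold has an exceptional fiber of multiplicity $N$. For a given closed manifold, a fixed Seifert fibration of the characteristic submanifold has only finitely many exceptional fibers. That manifold is therefore homeomorphic to $M(\Gamma_N)$ for only finitely many $N$. □

**Corollary 7.2.** *No embedded two-sphere in $\Omega(\Gamma_N)$ separates $\Lambda(\Gamma_N)$. In particular, $\Lambda(\Gamma_N)$ is a wild Cantor set, and no finite index subgroup of $\Gamma_N$ is a Schottky group.*

**Proof.** The limit set is homeomorphic to the boundary of a non-abelian free group, so it is a Cantor set. The ordinary set covers $M(\Gamma_N)$, so $\pi_2(\Omega(\Gamma_N))=0$. A sphere separating two limit points is essential in the complement of those two points, and so cannot lie in $\Omega(\Gamma_N)$.

A Cantor set that is not wild is separated by a sphere in its complement. So is the limit set of a Schottky group. Finally, passing to a subgroup of finite index does not change the limit set. □

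**Corollary 7.3.** *For $n\ge n_0$, the components of $\mathcal{CC}_n$ that contain no Schottky group fall into infinitely many $\operatorname{Aut}(F_n)$-orbits.*

**Proof.** For $N\ge2$, apply (K2) to $\Gamma_N$ a total of $n-n_0$ times. This gives a point of $\mathcal{CC}_n$ whose manifold at infinity is the connected sum of $M(\Gamma_N)$ with $n-n_0$ copies of $S^1\times S^2$.

By Theorem 7.1 and the uniqueness of prime decompositions, we obtain infinitely many manifolds, none of which belongs to a Schottky group. The homeomorphism type of the manifold at infinity is constant on components and is unaffected by a change of generators. □

## 8 The critical exponent

The first result of this section is a standard general position argument. We include it because the second shows that it is sharp.

**Theorem 8.1.** *A convex cocompact free group $\Gamma$ with $\delta(\Gamma)<1$ is a Schottky group.*

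**Proof.** Place $\Lambda(\Gamma)$ in $\mathbb R^3$, where it has Hausdorff dimension less than one. Consider a smooth map of an interval or a disc into $\mathbb R^3$. The translation vectors that make its image meet $\Lambda(\Gamma)$ form a set of dimension less than three. So the image can be moved off $\Lambda(\Gamma)$ by an arbitrarily small translation. Hence $\Omega(\Gamma)$ is connected and simply connected, and $\pi_1(M(\Gamma))\cong\Gamma$.

Let $n$ be the rank of $\Gamma$. By the prime decomposition theorem and the Poincaré conjecture, proved by Perelman, $M(\Gamma)$ is a connected sum of $n$ copies of $S^1\times S^2$. Cut it along $n$ spheres to obtain a simply connected piece, and lift that piece to $\Omega(\Gamma)$. By Alexander's theorem, the lift is the complement of the interiors of $2n$ disjoint smooth balls. Its side pairings are Schottky generators for $\Gamma$. □

**Theorem 8.2.** *For every $s>1$, the choices in Sections 5 and 6 can be made so that $\delta(\Gamma_1)\le s$.*

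**Proof.** Take $o$ on the axis of $a$. We apply Lemma 8.4 twice.

*Step 1: making $P_{A_1}(s)$ finite.* Let $D_1$ and $D_2$ shrink to points $x_1\in I$ and $x_2\in S'$. Then $b^{-1}o\to x_1$, $bo\to x_2$ and $|b|\to\infty$.

Choose compact neighborhoods $U_1,U_2$ of $x_1,x_2$ in $\overline{\mathbf H}-\operatorname{Fix}(a)$ such that all their $C$-translates are pairwise disjoint. These translates accumulate only at $\operatorname{Fix}(a)$. So each $U_i$ is at a definite Euclidean distance from all the other translates.

When the balls are small, Lemma 8.4 therefore applies, with $G=C$, $U=U_1\cup U_2$ and $u_i=b^{\pm1}$, to every reduced word ending in $b^{\pm1}$. These words contribute at most

$$\sum_{m\ge1}\big(2P_C(s)\,e^{s\kappa}e^{-s|b|}\big)^m$$

to $P_{A_1}(s)$. The sum is finite once the balls are small enough.

Every element of $A_1$ becomes such a word after right multiplication by $b$ or by $b^{-1}$. Hence $P_{A_1}(s)<\infty$. Fix this choice of $A_1$.

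*Step 2: widening the collar.* Let $\mathcal U\subset B$ contain one shortest element from each non-trivial double coset $CuC$.

Consider the half-strip in $P$ on which $f\ge0$ and whose projection to the axis of $a$ lies within $\ell$ of $o$. Let $U$ be its closure in $\overline{\mathbf H}$. By minimality, $u^{\pm1}o\in U$ for all $u\in\mathcal U$.

The points $o$ and $uo$, $u\in\mathcal U$, lie on distinct lifts of $\partial F$. They are therefore at least $2R$ apart from one another. Comparing areas in $P$, we obtain for $R\geq 1$

$$q(R):=\sum_{u\in\mathcal U}e^{-s|u|}\le \text{const}\int_{2R-1}^\infty e^{(1-s)t}\,dt ,$$

with a constant depending only on $s$. Thus $q(R)\to0$ as $R\to\infty$.

The set $U\cap S^3$ is a compact arc of $I$. It lies in $\Omega(A_1)$ and misses its images under $A_1-C$, and the translates of $U$ accumulate only on $\Lambda(A_1)$. Hence there is $\eta>0$ such that, for all large $R$, the points $u^{-1}o$ and $gu'o$ are at Euclidean distance at least $\eta$ whenever $u,u'\in\mathcal U$ and $g\in A_1-C$.

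For large $R$, Lemma 8.4 now applies to all products

$$g_1u_1\cdots g_mu_m,\qquad u_i\in\mathcal U,\quad g_1\in A_1,\quad g_2,\dots,g_m\in A_1-C ,$$

with $\kappa$ independent of $R$. These products contribute at most

$$\sum_{m\ge1}\big(P_{A_1}(s)\,e^{s\kappa}q(R)\big)^m$$

to $P_{\Gamma_1}(s)$. The sum is finite for large $R$.

Fix $u_0\in\mathcal U$. By the normal form for $A_1*_CB$, every element of $\Gamma_1$ becomes such a product after right multiplication by $u_0$ or by $bu_0$. Hence $P_{\Gamma_1}(s)<\infty$. □

Since $\Gamma_1$ is not a Schottky group, this completes the proof of Theorem 4.2.

**8.1 Technical lemmas.** Both lemmas rest on standard properties of $\mathrm{CAT}(-1)$ spaces [7], and they are independent of the results above.

**Lemma 8.3.** *There is a universal constant $\kappa_0$ with the following property. If $r\ge0$, $y\in\mathbf H$ and $\Phi(y)\ge r+\kappa_0$, then $S^3-T_r$ has angular diameter less than $1$ as seen from $y$.*

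**Proof.** The set $P_r=\{f\le r\}\subset P$ is convex. Let $x=p(y)$, and let $q$ be the point of $P_r$ nearest to $x$. Then $d(y,q)\ge d(x,q)\ge\kappa_0$.

Let $\xi\in S^3-T_r$. Then $p(\xi)$ lies in the closure of $P_r$ in $P\cup S$. So the geodesic from $x$ to $p(\xi)$ passes within a universal distance of $q$.

The projections of $y$ and $\xi$ to $P\cup S$ are at least $\kappa_0$ apart. If $\kappa_0$ is large, the geodesic joining these projections lies within a universal distance of the ray from $y$ to $\xi$. That ray therefore meets a ball of universal radius about $q$. The ball subtends an angle $O(e^{-\kappa_0})$ at $y$. □

In the next lemma, Euclidean distances are measured in the ball model centered at $o$.

**Lemma 8.4.** *Let $G$ be discrete, let $U\subset\overline{\mathbf H}-\Lambda(G)$ be compact, and let $\eta>0$. There are constants $\kappa$ and $L_0$ with the following property. Let $g_1,\dots,g_m\in G$ and $u_1,\dots,u_m\in PU(2,1)$ satisfy*

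- *$u_i^{\pm1}o\in U$ and $|u_i|\ge L_0$ for all $i$;*
- *$u_i^{-1}o$ and $g_{i+1}u_{i+1}o$ are at Euclidean distance at least $\eta$ for $i<m$.*

*Then*

$$|g_1u_1\cdots g_mu_m|\ge\sum_{i=1}^m\big(|g_i|+|u_i|-\kappa\big).$$

**Proof.** Write $(x|y)$ for the Gromov product at $o$, and put $v_i=g_iu_i$. The closure of $Go$ and the set $U$ have no common point in $S^3$. So $(g^{-1}o\,|\,x)$ is bounded for $g\in G$ and $x\in U$. Hence, for some constant $\kappa_1$,

$$|v_i|\ge|g_i|+|u_i|-\kappa_1,\qquad (u_i^{-1}o\,|\,v_i^{-1}o)\ge|u_i|-\kappa_1 .$$

If $L_0$ is large, the second inequality places $v_i^{-1}o$ within Euclidean distance $\eta/2$ of $u_i^{-1}o$. Then $v_i^{-1}o$ and $v_{i+1}o$ are at Euclidean distance at least $\eta/2$. So $(v_i^{-1}o\,|\,v_{i+1}o)\le\kappa_2$, where $\kappa_2$ depends only on $\eta$.

Consider the broken geodesic through $o,\ v_1o,\ v_1v_2o,\dots,\ v_1\cdots v_mo$. The Gromov product at each corner is at most $\kappa_2$, and each segment has length at least $L_0-\kappa_1$. For large $L_0$, the local-to-global principle gives

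$$|v_1\cdots v_m|\ge\sum_i|v_i|-m\kappa_3,$$

where $\kappa_3$ depends only on $\kappa_2$. Take $\kappa=\kappa_1+\kappa_3$. □

## References

[1] M. Baker and D. Cooper, *A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds*, J. Topol. 1 (2008).

[2] M. Bestvina and D. Cooper, *A wild Cantor set as the limit set of a conformal group action on $S^3$*, Proc. Amer. Math. Soc. 99 (1987).

[3] M. Bourdon, *Structure conforme au bord et flot géodésique d'un CAT(−1)-espace*, Enseign. Math. 41 (1995).

[4] B. H. Bowditch, *Geometrical finiteness with variable negative curvature*, Duke Math. J. 77 (1995).

[5] V. Chuckrow, *On Schottky groups with applications to Kleinian groups*, Ann. of Math. 88 (1968).

[6] M. H. Freedman and R. Skora, *Strange actions of groups on spheres*, J. Differential Geom. 25 (1987).

[7] É. Ghys and P. de la Harpe (eds.), *Sur les groupes hyperboliques d'après Mikhael Gromov*, Birkhäuser, 1990.

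[8] R. Gitik, *Ping-pong on negatively curved groups*, J. Algebra 217 (1999).

[9] W. M. Goldman, *Complex Hyperbolic Geometry*, Oxford University Press, 1999.

[10] W. M. Goldman, M. Kapovich and B. Leeb, *Complex hyperbolic manifolds homotopy equivalent to a Riemann surface*, Comm. Anal. Geom. 9 (2001).

[11] M. Gromov, H. B. Lawson and W. Thurston, *Hyperbolic 4-manifolds and conformally flat 3-manifolds*, Publ. Math. IHÉS 68 (1988).

[12] O. Guichard and A. Wienhard, *Anosov representations: domains of discontinuity and applications*, Invent. Math. 190 (2012).

[13] W. Jaco, *Lectures on Three-Manifold Topology*, CBMS Regional Conference Series 43, Amer. Math. Soc., 1980.

[14] M. Kapovich, *Flat conformal structures on 3-manifolds, I: the existence problem*, J. Differential Geom. 38 (1993).

[15] M. Kapovich, *Kleinian groups in higher dimensions*, in Geometry and Dynamics of Groups and Spaces, Progr. Math. 265, Birkhäuser, 2008.

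[16] M. Kapovich, *A survey of complex hyperbolic Kleinian groups*, in In the Tradition of Thurston II, Springer, 2022.

[17] B. Maskit, *A characterization of Schottky groups*, J. Analyse Math. 19 (1967).

[18] B. Maskit, *Kleinian Groups*, Springer, 1988.

[19] S. Matsumoto, *Foundations of flat conformal structure*, in Aspects of Low Dimensional Manifolds, Adv. Stud. Pure Math. 20, 1992.

[20] B. Mazur, *A note on some contractible 4-manifolds*, Ann. of Math. 73 (1961).

[21] J. R. Parker and P. Will, *A complex hyperbolic Riley slice*, Geom. Topol. 21 (2017).

[22] R. E. Schwartz, *Degenerating the complex hyperbolic ideal triangle groups*, Acta Math. 186 (2001).

[23] R. E. Schwartz, *Real hyperbolic on the outside, complex hyperbolic on the inside*, Invent. Math. 151 (2003).

[24] P. Scott, *Subgroups of surface groups are almost geometric*, J. London Math. Soc. 17 (1978); correction, 32 (1985).

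[25] A. Traaseth and T. Weisman, *Combination theorems for geometrically finite convergence groups*, arXiv preprint, 2023.
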